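\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gf}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\noi}{\par\medskip\noindent}

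\begin{document}

\title{A Sharp Geometric Effective Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section*{Introduction}

The aim of this paper is to determine the order to which a function must
vanish along the zero locus of an ideal to be sure of lying in the ideal. We
work on a smooth complex projective variety $X$ of dimension $n$, with an ideal
sheaf generated by sections of an ample line bundle $L$. Ein and Lazarsfeld
\cite{EL} proved that order $n\cdot\deg_L(X)$ is enough. They suggested that
the factor $n$ might be removed, both from this statement and from its global
companion. We prove that it can be, and the resulting bound is optimal. It
follows from a more precise theorem, in which the order required along a
component of the zero locus is computed from the distinguished subvarieties
lying on that component.

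\subsection*{Background}

Following work of Brownawell \cite{B1}, Koll\'ar \cite{Kollar} showed that an
ideal $J\subseteq\CC[T_0,\dots,T_n]$ generated by forms of degree $d\ge3$
contains $(\sqrt J)^{d^n}$. Brownawell \cite{B2} then replaced this power of
the radical by a product of powers of primes.

Ein and Lazarsfeld moved the problem to a smooth projective variety, and they
replaced products by orders of vanishing. Suppose that $\JJ\otimes L$ is
globally generated, and write $(\sqrt\JJ)^{<a>}$ for the sheaf of functions
having multiplicity $\ge a$ at every zero of $\JJ$. Their main theorem implies
that
\[
(\sqrt\JJ)^{\,n\deg_L(X)}\subseteq(\sqrt\JJ)^{<n\deg_L(X)>}\subseteq\JJ,
\qquad \deg_L(X)=\int_Xc_1(L)^n .
\]
It also gives a global division theorem for sections vanishing to order
$(n+1)\deg_L(X)$. The question raised in the introduction to \cite{EL} is
whether $\deg_L(X)$ suffices in all of these statements.

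For the ordinary power the answer is known. The inclusion
$(\sqrt\JJ)^{\deg_L(X)}\subseteq\JJ$ is due to Jelonek \cite{Jelonek} when $L$
is very ample. Li, Meng, Su and Zhu \cite{LMSZ} recently proved it for ample
$L$, indeed on any projective Cohen--Macaulay scheme of pure dimension over a
field, together with a version for products of primes. These results do not
give a test by orders of vanishing. When the zero locus is singular the
symbolic power can be much larger than the ordinary one, and the comparison
theorem of \cite{ELS} brings back a factor equal to the codimension. To our
knowledge the symbolic and global parts of the question have remained open.

\subsection*{Set-up and Statements}

Let $s_1,\dots,s_m$ be non-zero sections of $L=\OO_X(D)$. Denote by $\JJ$ the
ideal sheaf they generate and by $Z$ its zero set. Let $\nu:V\to X$ be the
normalized blow-up of $\JJ$, and write
\[
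\JJ\cdot\OO_V=\OO_V(-E),\qquad E=\sum r_iE_i .
\]
The images $Z_i=\nu(E_i)$, which need not be distinct, are the distinguished
subvarieties of Fulton and MacPherson \cite[\S6.1]{Fulton}. The $s_j$ define a
morphism $\psi:V\to\PP^{m-1}$. Besides $r_i$ we attach to $E_i$ three positive
integers:
\begin{itemize}
\item $c_i$, the codimension of $Z_i$ in $X$;
\item $e_i$, the degree of $\OO_V(-E)$ on a general fibre of $E_i\to Z_i$;
\item $\ell_i=1+\dim\psi(E_i)$, which satisfies $c_i\le\ell_i\le\min(m,n)$.
\end{itemize}
For an irreducible component $Y$ of $Z$, put
\[
a(Y)=\sum_{Z_i\subseteq Y}r_i\,(e_i+\ell_i-c_i).
\]
We write $\deg_L(W)=\int_Wc_1(L)^{\dim W}$, and $\II_W^{<a>}$ for the sheaf of
germs vanishing to order $\ge a$ along a subvariety $W$.

\begin{introtheorem}
Assume that $L$ is ample.
\begin{enumerate}
\item[(i).] One has
\[
\sum_i r_i\big(e_i\deg_L(Z_i)+\ell_i-c_i\big)\le\deg_L(X).
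\]
In particular $a(Y)\le\deg_L(X)$ for every component $Y$ of $Z$.
\item[(ii).] As $Y$ runs over the irreducible components of $Z$,
\[
\bigcap_Y\II_Y^{<a(Y)>}\subseteq\JJ .
\]
\item[(iii).] Let $A$ be a divisor such that $A-\min(m,n+1)D$ is big and nef.
If $\phi\in H^0(X,\OO_X(K_X+A))$ vanishes to order $\ge a(Y)$ along each $Y$,
then
\[
\phi=\sum s_jh_j\quad\text{with}\quad h_j\in H^0(X,\OO_X(K_X+A-D)).
\]
\item[(iv).] The conclusions of \textup{(ii)} and \textup{(iii)} also hold for
germs and sections that vanish to order $\ge\ell_ir_i-c_i+1$ along each $Z_i$.
\end{enumerate}
\end{introtheorem}

The main theorem of \cite{EL} gives $\sum r_i\deg_L(Z_i)\le\deg_L(X)$, and it
requires order $\min(m,n)r_i$ along $Z_i$ in the local case and
$\min(m,n+1)r_i$ in the global case. Thus (i) and (iv) contain it. The
principal statements are (ii) and (iii). Together with their extension to
powers of $\JJ$, they give the following.

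\begin{introcorollary}
\begin{enumerate}
\item[(a).] One has $(\sqrt\JJ)^{<\deg_L(X)>}\subseteq\JJ$. More generally,
\[
(\sqrt\JJ)^{<q\deg_L(X)>}\subseteq\JJ^q\quad\text{for every }q\ge1 .
\]
\item[(b).] Suppose that $(k-\min(m,n+1))D-K_X$ is big and nef, as it is for
all large $k$. Then every section of $\OO_X(kD)$ with multiplicity
$\ge\deg_L(X)$ at all points of $Z$ has the form $\sum s_jh_j$, with
$h_j\in H^0(X,\OO_X((k-1)D))$.
\end{enumerate}
\end{introcorollary}

The case $q=1$ of (a), with (b), answers the question of \cite{EL} in full. One
could ask for more, namely for exponents $a_i$ with
$\bigcap\II_{Z_i}^{<a_i>}\subseteq\JJ$ and $\sum a_i\deg_L(Z_i)\le\deg_L(X)$.
It is shown in \cite{EL} that $a_i=r_i$ can fail. We will see in Example
\ref{weighted} that every choice can fail.

The proof has three steps. In \S1 we prove a division theorem of Skoda type
whose hypothesis involves only the divisors $E_i$ and their discrepancies. In
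\S2 we show that the orders $a(Y)$ guarantee this hypothesis. The new
ingredient there is a bound for the conductor of a general residual curve
(Lemma \ref{conductor}). In \S3 we prove the degree bound by the method of
\cite[\S3]{EL}, retaining terms that are discarded there. Throughout we cut by
one general section at a time and set aside what falls into $Z$, as in
\cite{Kollar} and in the St\"uckrad--Vogel algorithm (cf.\ \cite{vG}). This
procedure is combined with Grothendieck duality in \cite{LMSZ}, and we also
rely on duality.

\subsection*{Examples}

\noi\textbf{Example 1.} The standard example shows that the exponents in the
Corollary cannot be lowered. On $\PP^n$ take
\[
s_1=T_1^d,\qquad s_j=T_{j-1}T_0^{d-1}-T_j^d\quad(2\le j\le n).
\]
In the chart $T_0=1$, the equations $s_2=\dots=s_n=0$ define a smooth curve
with coordinate $T_n$, on which $s_1=T_n^{d^n}$. Hence $T_n^{qd^n-1}\notin\JJ^q$
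at the origin, while $\deg_L(X)=d^n$.

\noi\textbf{Example 2.} In the body of the paper the $s_j$ may be sections of
different bundles. Let $P_1,\dots,P_m\in\CC[t_1,\dots,t_n]$ have degrees
$d_1\ge\dots\ge d_m\ge1$, and let
\[
\kappa=d_1\cdots d_{\min(m,n)-1}\cdot d_m
\]
be Koll\'ar's number. If a polynomial $\phi\ne0$ vanishes to order $\ge\kappa$
at every common zero of the $P_j$, then $\phi=\sum g_jP_j$. One can take
\[
\deg(g_jP_j)\le\max\{\deg\phi+\kappa,\ d_1+\dots+d_{n+1}-n\},
\]
the second entry being omitted when $m\le n$. To see this, homogenize $\phi$ to
the indicated degree, so that it also vanishes to order $\ge\kappa$ at
infinity, and apply Theorem \ref{mixed} on $\PP^n$.

\section{Notation and Conventions}

\noi(0.1). We work over $\CC$, and varieties are irreducible. If $W$ is a
subvariety of a smooth variety $X$, then $\mm_W$ is the maximal ideal of
$\OO_{X,W}$. A function \emph{vanishes to order $\ge a$ along $W$} if it lies
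in $\mm_W^a$. This is the same as having multiplicity $\ge a$ at a general
point of $W$, or at every point. A derivation lowers the order by at most one.

\noi(0.2). The Kawamata--Viehweg theorem states that
$H^j(X,\OO_X(K_X+B))=0$ for $j>0$ when $X$ is smooth and projective and $B$ is
big and nef.

\noi(0.3). A scheme $S$ of finite type over $\CC$ carries Grothendieck's
residual complex
\[
\KK_S=\bigoplus_W\KK_S(W).
\]
Here $W$ runs over the subvarieties of $S$, and $\KK_S(W)$ is the constant
sheaf on $W$ given by an injective hull of $\CC(W)$ over $\OO_{S,W}$. The
differential $\partial$ is $\OO_S$-linear and lowers $\dim W$ by one, and the
construction commutes with restriction to open sets. We use the following
standard facts (see \cite[Ch.~VI and Theorem VII.2.1]{RD}, \cite{Conrad},
\cite{Ye}).

\begin{enumerate}
\item[(a).] If $S$ is a smooth variety, then $\KK_S$ is the Cousin complex, a
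flasque resolution of $\omega_S$. A regular top form $\eta$ and a regular
sequence $t_1,\dots,t_j$ determine a generalized fraction
$\gf{\eta}{t_1,\dots,t_j}$. It is a sum of local cohomology classes, one in
$\KK_S(W)$ for each component $W$ of $\{t_1=\dots=t_j=0\}$. It is killed by
$\partial$ and by each $t_h$, and it is unchanged when a common factor is
cancelled from $\eta$ and some $t_h$. With suitable sign conventions, if
$t_1,\dots,t_{j+1}$ is regular then
\[
\partial\Big(t_{j+1}^{-1}\gf{\eta}{t_1,\dots,t_j}\Big)
=\gf{\eta}{t_1,\dots,t_{j+1}} .
\]
\item[(b).] A proper map $\nu:S'\to S$ has a trace $\Tr:\nu_*\KK_{S'}\to\KK_S$,
which is an $\OO_S$-linear morphism of complexes. It is the identity over an
open set where $\nu$ is an isomorphism. It kills $\KK_{S'}(W)$ when
$\dim\nu(W)<\dim W$.
\item[(c).] Let $\Gamma$ be a reduced closed subscheme of pure codimension $j$
in a smooth variety $S$. Then $\KK_\Gamma$ is the part of $\KK_S$ killed by
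$\II_\Gamma$. Its first term consists of the rational top forms on $\Gamma$,
and those killed by $\partial$ make up the dualizing sheaf $\omega_\Gamma$. If
$t_1,\dots,t_j$ generate $\II_\Gamma$ generically, then
$\gf{\eta}{t_1,\dots,t_j}$ corresponds to the residue
$\pm\eta/(dt_1\wedge\dots\wedge dt_j)$. The normalization $\tilde\Gamma$
satisfies $\omega_{\tilde\Gamma}=
\mathcal{H}om(\OO_{\tilde\Gamma},\omega_\Gamma)$. Hence the product of a
section of $\omega_\Gamma$ with an element of the conductor has no poles along
divisors of $\tilde\Gamma$.
\end{enumerate}

\section{A Division Theorem}

In this section we prove a criterion for membership in $\JJ^q$ that is tested
on the divisors $E_i$ alone. We begin by describing the setting used in the
rest of the paper.

Let $X$ be a smooth projective variety of dimension $n$. Let $L_1,\dots,L_m$ be
line bundles such that each $L_j\otimes L_{j+1}^{-1}$ is globally generated,
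and let $s_j\in H^0(X,L_j)$ be non-zero sections. Define $\JJ$, $Z$,
$\nu:V\to X$, $E=\sum r_iE_i$, $Z_i$, $c_i$ and $e_i$ as in the Introduction.
Put $v_i=\ord_{E_i}$, and let $k_i$ be the order of vanishing along $E_i$ of the
pull-back of a local generator of $\omega_X$. Since $c_i$ local coordinates
vanish on $Z_i$, one has $k_i\ge c_i-1$.

Each $s_j$ determines a section $s_j'$ of $M_j=\nu^*L_j(-E)$, and the $s'_j$
have no common zero. Choose general sections
$u_{jh}\in H^0(X,L_j\otimes L_h^{-1})$ for $h>j$, and set
\[
f_j=s_j+\sum_{h>j}u_{jh}s_h,\qquad
\Gamma_j=\{f_1'=\dots=f_j'=0\}\subseteq V,\qquad\Gamma_0=V,
\]
where $f'_j$ is the section of $M_j$ determined by $f_j$. We call
$f_1,\dots,f_m$ a \emph{general sequence}.

The linear system in which $f_j'$ moves has no base point on $\Gamma_{j-1}$.
Indeed, $s_j',\dots,s_m'$ would vanish at such a point, and then so would
$s'_{j-1},\dots,s'_1$. Bertini's theorem therefore lets us arrange the
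following.
\begin{enumerate}
\item[(G1).] For each $F$ in any prescribed finite collection of closed subsets
of $V$, one has $\dim(F\cap\Gamma_j)\le\dim F-j$.
\item[(G2).] On the smooth locus of $V$, the sections $f_1',\dots,f_j'$ cut out
$\Gamma_j$ transversally, and $\Gamma_j$ is transverse to the smooth locus of
$E_{\rm red}$.
\end{enumerate}
The collection in (G1) will always contain $V$, $E$ and the singular loci of
$V$ and $E_{\rm red}$. Thus $\Gamma_{j-1}$ has pure codimension $j-1$, and
$\Gamma_{j-1}\cap E$ has pure codimension $j$. Let $T$ be a component of the
latter. At the generic point of $T$ the variety $V$ is smooth, only one $E_i$
is present, and $f_j'$ is a unit. If $\tau$ is a local equation of $E_i$, then
$f_1',\dots,f_{j-1}',\tau$ is a regular system of parameters there.

Let $\ell_i$ be the largest $j$ such that $\Gamma_{j-1}$ meets $E_i$ for a
general sequence. When all $L_j$ equal $L$, the set $\Gamma_j$ is the preimage
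under $\psi$ of a general linear space of codimension $j$, so this agrees with
the earlier definition. We have $\ell_i\le\min(m,n)$, because $\Gamma_m$ and
$\Gamma_n\cap E$ are empty. We have $\ell_i\ge c_i$, because the $M_j$ are
ample on the fibres of $\nu$.

Put $p=\min(m,n+1)$, so that $\Gamma_p=\emptyset$. For a multi-index $b$ write
$s^b=\prod s_j^{b_j}$ and $L^{b}=\bigotimes L_j^{b_j}$, and for a set $I$ of
indices write $L_I=\bigotimes_{j\in I}L_j$.

\begin{proposition}\label{division}
Let $q\ge1$, let $N$ be a line bundle on $X$, and let $U\subseteq X$ be open.
Assume that
\begin{equation}\label{van}
H^{|I|-1}(U,N\otimes L_I^{-1}\otimes L^{-b})=0
\end{equation}
for all $I\subseteq\{1,\dots,p\}$ with $|I|\ge2$ and all $b\in\NN^p$ with
$|b|<q$. Suppose that $\phi\in H^0(U,N)$ satisfies
\begin{equation}\label{val}
v_i(\phi)+k_i\ge(\ell_i+q-1)\,r_i\quad\text{whenever $Z_i$ meets $U$.}
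\end{equation}
Then $\phi=\sum_{|b|=q}h_bs^b$ for some $h_b\in H^0(U,N\otimes L^{-b})$.
\end{proposition}

\begin{proof}
We work over $U$. We regard $\phi$ as a top form with values in
$N\otimes\omega_X^{-1}$, and we suppress the evident twists by line bundles.
Let $\cA$ be the symmetric algebra of $L_1^{-1}\oplus\dots\oplus L_p^{-1}$
modulo its part of degree $\ge q$. Let $z_j$ be the tautological section of
$\cA\otimes L_j$, and put $g_j=f_j-z_j$. (When $q=1$, this means $\cA=\OO_X$
and $g_j=f_j$.)

For $0\le j\le p$ define a section of $\KK_V\otimes\nu^*\cA$ by
\[
\gamma_j=\sum_{b\in\NN^j,\ |b|<q}z^b\,
\gf{\nu^*\phi}{f_1^{b_1+1},\dots,f_j^{b_j+1}} .
\]
The fractions are formed on $V-E$, so $\gamma_j$ has components only at the
generic points of $\Gamma_j$. Thus $\gamma_0=\nu^*\phi$ and $\gamma_p=0$. For
$h\le j$ the sum $g_h\gamma_j$ telescopes to zero. At the generic points of
$\Gamma_{j-1}$ the section $g_j$ is invertible, and we set
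\[
\xi_j=g_j^{-1}\gamma_{j-1}=\sum_{a<q}z_j^a\,f_j^{-a-1}\,\gamma_{j-1}.
\]
Applying (0.3)(a) on $V-E$ gives
\begin{equation}\label{boundary}
\partial\xi_j=\gamma_j+\rho_j,
\end{equation}
where $\rho_j$ is a sum of terms indexed by the components $T$ of
$\Gamma_{j-1}\cap E$.

Consider such a component $T\subseteq E_i$, so that $j\le\ell_i$. Near its
generic point we have $f_h=\tau^{r_i}f_h'$, and $f'_j$ is a unit. Hence the
coefficient of $z^b$ in $\xi_j$ is
\begin{equation}\label{local}
\tau^{\,v_i(\phi)+k_i-(j+|b|)r_i}\,
\gf{\eta}{(f_1')^{b_1+1},\dots,(f'_{j-1})^{b_{j-1}+1}}
\end{equation}
for a regular form $\eta$. By \eqref{val} the exponent of $\tau$ is
non-negative, so \eqref{local} is killed by $\partial$ near the generic point
of $T$. Therefore $\rho_j=0$.

Now let $(K_\bullet,\delta)$ be the Koszul complex of $g_1,\dots,g_p$ over
$\cA$, tensored with $N$, and denote its generators by
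$\varepsilon_1,\dots,\varepsilon_p$. Thus
$K_j=\bigoplus_{|I|=j}N\otimes\cA\otimes L_I^{-1}$, and \eqref{van} says that
$H^{j-1}(U,K_j)=0$ for $j\ge2$. Put
\[
\zeta_j=\Tr(\xi_j)\,\varepsilon_j\wedge\dots\wedge\varepsilon_1 .
\]
This is a cochain of degree $j-1$ in the Cousin resolution of $K_j$. The trace
is linear and commutes with $\partial$, so the relations above give
\[
\delta\zeta_1=\phi,\qquad\delta\zeta_j=\partial\zeta_{j-1}\quad(2\le j\le p),
\qquad\partial\zeta_p=0 .
\]
If $p\ge2$, then $\zeta_p=\partial\zeta$ for some $\zeta$. Replacing
$\zeta_{p-1}$ by $\zeta_{p-1}-\delta\zeta$ makes it a cocycle and does not
change $\delta\zeta_{p-1}$. Repeating this, we arrive at a cocycle $\zeta_1$,
that is, a section of $K_1$ on $U$, with $\delta\zeta_1=\phi$.

So $\phi=\sum(f_j-z_j)h_j(z)$ in $N\otimes\cA$, where the $h_j$ are polynomials
of degree $<q$ in $z$. In the full symmetric algebra, the difference of the two
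sides is homogeneous of degree $q$ in $z$. Substituting $z_j=f_j$ expresses
$\phi$ as a combination of monomials of degree $q$ in the $f_j$, and hence in
the $s_j$.
\end{proof}

\begin{remark}
The theorem of Skoda \cite{Skoda}, in the algebraic form of \cite{Lipman} and
\cite[\S1]{EL}, imposes an inequality like \eqref{val} at every divisor of a
resolution. The proof above is an algebraic counterpart of Andersson's method
\cite{Andersson}, which pairs the Koszul complex with a residue current. If
every $\ell_i$ is replaced by $m$, the local case of the Proposition can also
be deduced by duality from the main theorem of \cite{MMRS}. For the sharp bound
we use the individual numbers $\ell_i$.
\end{remark}

\section{Orders of Vanishing}

We keep the notation of \S1. Our object is to deduce \eqref{val} from vanishing
along the components of $Z$. We will raise the lower bound for $v_i(\phi)+k_i$
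in steps, from $c_ir_i$ to $\ell_ir_i$. The first lemma converts extra orders
of vanishing into a gain for $v_i$. It is a valuative form of the classical
fact that a function is integral over the product of the maximal ideal and its
Jacobian ideal (compare \cite{EM}).

\begin{lemma}\label{derivative}
Let $W=Z_i$. Suppose that $0\ne\phi\in\OO_{X,W}$ vanishes to order
$\ge b(Y)+\mu$ along each component $Y\supseteq W$ of $Z$, where $b(Y)$ and
$\mu$ are non-negative integers. Then there is a non-zero $g\in\OO_{X,W}$,
vanishing to order $\ge b(Y)$ along each such $Y$, with
\[
v_i(\phi)\ge v_i(g)+\mu\,v_i(\mm_W).
\]
\end{lemma}

\begin{proof}
By induction we may take $\mu=1$. Then $\phi\in\mm_W$, so $v_i(\phi)>0$. Let
$x_1,\dots,x_c$ generate $\mm_W$, where $c=c_i$, and let
$t_1,\dots,t_{n-c}\in\OO_{X,W}$ lift a transcendence basis of $\CC(W)$. The
differentials of these $n$ functions form a basis of $\Omega^1_X$ at the
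generic point of $W$.

The $t$'s extend to a lift of a transcendence basis of $\CC(E_i)$. Together
with a local equation $\tau$ of $E_i$, this lift forms a coordinate system at
the generic point of $E_i$. In these coordinates let
$\theta=\tau\,\partial/\partial\tau$. Then $\theta$ kills the $t$'s and does
not decrease $v_i$. Moreover $v_i(\theta\phi)=v_i(\phi)$, because $v_i(\phi)>0$
and the characteristic is zero. The identity
\[
\theta\phi=\sum_{h=1}^c\frac{\partial\phi}{\partial x_h}\,\theta x_h
\]
now shows that $v_i(\phi)\ge v_i(\partial\phi/\partial x_h)+v_i(\mm_W)$ for some
$h$. Take $g=\partial\phi/\partial x_h$.
\end{proof}

It remains to make the first step, where $v_i$ has not been met before. Fix a
distinguished subvariety $W$ of codimension $c$, and put
\[
\mu(W)=\sum_{Z_h=W}r_he_h .
\]
(This is the $j$-multiplicity of $\JJ$ at $W$ in the sense of \cite{AM}.) Let
$\Gamma=\nu(\Gamma_{c-1})$, with its reduced structure. It is a curve at the
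generic point of $W$.

Consider the components $T$ of $\Gamma_{c-1}\cap E$ that dominate $W$. They
have the same dimension as $W$, and $\Gamma_{c-1}$ is smooth at their generic
points. So they correspond to the maximal ideals of the normalization of
$\OO_{\Gamma,W}$. Applying (G1) to the sets $\nu^{-1}(W)\cap E_h$, we see that
each $T$ lies on an $E_h$ with $Z_h=W$. For such an $h$, (G2) gives
$\nu_*[\Gamma_{c-1}\cap E_h]=e_h[W]$. Thus every such $E_h$ contains some $T$.
Writing $r_T=r_h$ for $T\subseteq E_h$, we get
\begin{equation}\label{mu}
\sum_Tr_T\,[\CC(T):\CC(W)]=\mu(W).
\end{equation}
We denote by $\ord_T$ the order of vanishing along $T$ on $\Gamma_{c-1}$.

\begin{lemma}\label{conductor}
Let $\cc$ be the conductor of $\OO_{\Gamma,W}$. Then for every $T$,
\[
\ord_T(\cc)+r_T\le\mu(W)\cdot\ord_T(\mm_W).
\]
\end{lemma}

\begin{proof}
The ring $\OO_{X,W}$ contains a field $k=\CC(t_1,\dots,t_{n-c})$ over which
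$\CC(W)$ is finite. Extend scalars from $k$ to its algebraic closure $K$, and
localize at a maximal ideal. This base change is a limit of \'etale ones, so it
respects normalizations, conductors, orders and transversality. It splits each
$T$ into $[\CC(T):\CC(W)]$ points. We may therefore assume that $W$ is a closed
point of a smooth $c$-dimensional variety over $K$, that the $T$ are points at
which the curve $\Gamma_{c-1}$ meets $E_{\rm red}$ transversally, and that
$\sum r_T=\mu:=\mu(W)$.

Choose coordinates $x_1,\dots,x_c$ at $W$ with $x_1$ general, so that
\[
n_T:=\ord_T(x_1)=\ord_T(\mm_W)\quad\text{for all }T.
\]
The completion $R$ of $\OO_{\Gamma,W}$ is finite of rank $\sum n_T$ over
$K[[x_1]]$. Let $d=\prod n_T$, and consider the local $K$-algebra homomorphisms
\[
\alpha:R\longrightarrow K[[t]]\quad\text{with}\quad\alpha(x_1)=t^d .
\]
We call them arcs. Exactly $n_T$ of them pass through the branch $T$, and for
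these the order $\rho(\alpha)=\ord_t\alpha(\JJ)$ equals $dr_T/n_T$. Hence
\begin{equation}\label{sumrho}
\sum_\alpha\rho(\alpha)=d\mu .
\end{equation}

The main point is that distinct arcs cannot be too close.

\medskip\noindent\emph{Claim. If $\alpha(x_h)\equiv\beta(x_h)$ modulo
$t^{\rho(\alpha)+1}$ for all $h$, then $\alpha=\beta$.}\medskip

To prove this, put $\rho=\rho(\alpha)$ and $S=K[z][[t]]$. Join the two arcs by
the homomorphism
\[
\sigma:K[[x_1,\dots,x_c]]\longrightarrow S,\qquad
\sigma(x_h)=\alpha(x_h)+z\big(\beta(x_h)-\alpha(x_h)\big).
\]
Then $\sigma(f)\equiv\alpha(f)$ modulo $t^{\rho+1}$ for every $f$. It follows
that $\JJ\cdot S=t^\rho S$, so $\Spec S\to X$ lifts to the blow-up of $\JJ$.
Since $S$ is normal and the generic point maps outside $Z$, it lifts further to
$V$.

The classes of $\sigma(s_j)/t^\rho$ modulo $t$ do not depend on $z$. So the
affine line $\{t=0\}$ maps to a single point of the blow-up. As $V$ is finite
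over the blow-up and the line is connected, it maps to a single point of $V$.
Setting $z=0$ and $z=1$, we see that $\alpha$ and $\beta$ pass through the same
branch $T$. All closed points of $\Spec S$ lie on $\{t=0\}$, so $\sigma$
extends to $\OO_{V,T}$.

Let $\tau$ be a local equation of $E_{\rm red}$ at $T$. Then
$\sigma(\tau)^{r_T}$ generates $t^\rho S$, and so $\sigma(\tau)=t^{\rho/r_T}u$
for a unit $u\in S$. The reduction of $u$ modulo $t$ is a unit of $K[z]$, hence
a constant. Therefore $\alpha(\tau)/\beta(\tau)\equiv1$ modulo $t$. By
transversality $\tau$ is a uniformizer on the branch $T$. Consequently the same
congruence holds for any uniformizer, and in particular for a uniformizer
$\pi$ with $\pi^{n_T}=x_1$. But $\alpha(\pi)/\beta(\pi)$ is a root of unity, so
it equals $1$. This proves the Claim.

Now let $y$ be a general linear combination of the $x_h$. By the Claim,
\[
\ord_t\big(\alpha(y)-\beta(y)\big)\le\rho(\beta)\quad
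\text{whenever }\alpha\ne\beta .
\]
The characteristic polynomial $P(Y)=\prod_\beta(Y-\beta(y))$ of $y$ thus has
distinct roots, and its coefficients lie in $K[[x_1]]$. By Lagrange's
interpolation formula, $P'(y)$ multiplies the normalization of $R$ into
$K[[x_1]][y]$. So $P'(y)\in\cc R$. For an arc $\alpha$ through $T$,
\eqref{sumrho} gives
\[
\ord_t\alpha\big(P'(y)\big)\le\sum_{\beta\ne\alpha}\rho(\beta)
=d\mu-\rho(\alpha).
\]
Multiplying by $n_T/d$, we obtain $\ord_TP'(y)\le\mu n_T-r_T$.
\end{proof}

\begin{lemma}\label{first}
Let $W=Z_i$ have codimension $c$. Suppose that $0\ne g\in\OO_{X,W}$ satisfies
\[
v_h(g)+k_h\ge(c-1)r_h
\]
for all $h$ with $Z_h\supsetneq W$ and $\ell_h\ge c-1$. Then
\[
v_i(g)+k_i+\mu(W)\,v_i(\mm_W)\ge c\,r_i .
\]
\end{lemma}

\begin{proof}
If $c=1$, then $\mu(W)=r_i$ and there is nothing to prove. Assume $c\ge2$. Work
on a neighborhood of the generic point of $W$ on which $g$ is regular, all
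bundles are trivial, and every $Z_h$ contains $W$. Make the construction in the
proof of Proposition \ref{division} with $q=1$ and $\phi=g\,dx$, where $dx$
generates $\omega_X$. By \eqref{boundary},
\[
\partial\xi_{c-1}=\gamma_{c-1}+\rho_{c-1}.
\]
The terms of $\rho_{c-1}$ sit on subvarieties of dimension $n-c+1$, each lying
in some $E_h$ with $\ell_h\ge c-1$. If $Z_h\ne W$, the term vanishes by
\eqref{local} and the hypothesis. If $Z_h=W$, the subvariety is contracted by
$\nu$, so the term has trace zero. Hence
$\Tr\gamma_{c-1}=\partial\Tr\xi_{c-1}$ is killed by $\partial$. By (G2) it is
also killed by $\II_\Gamma$. According to (0.3)(c), the rational form
\[
\vartheta=\frac{g\,dx}{df_1\wedge\dots\wedge df_{c-1}}
\]
on $\Gamma$ is therefore a section of $\omega_\Gamma$.

Choose a component $T\subseteq E_i$ of $\Gamma_{c-1}\cap E$ dominating $W$.
Write $\nu^*(g\,dx)=\tau^{v_i(g)+k_i}\eta$. By (G1) we may assume that the
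sequence was chosen so that $\eta$ does not vanish at the generic point of $T$,
and so that $\ord_T(\mm_W)=v_i(\mm_W)$. On $\Gamma_{c-1}$ we have
\[
\vartheta=\tau^{\,v_i(g)+k_i-(c-1)r_i}\cdot
\frac{\eta}{df_1'\wedge\dots\wedge df'_{c-1}},
\]
and the last factor has order zero along $T$. Since $\cc\cdot\vartheta$ has no
pole along $T$,
\[
v_i(g)+k_i-(c-1)r_i+\ord_T(\cc)\ge0 .
\]
Now apply Lemma \ref{conductor}.
\end{proof}

We can now prove the criterion that we need. As in the Introduction, let
$a(Y)=\sum_{Z_h\subseteq Y}r_h(e_h+\ell_h-c_h)$.

\begin{proposition}\label{orders}
Suppose that $\phi\in\OO_{X,Z_i}$ vanishes to order $\ge a(Y)+(q-1)r_i$ along
each component $Y\supseteq Z_i$ of $Z$. Then
\[
v_i(\phi)+k_i\ge(\ell_i+q-1)\,r_i .
\]
\end{proposition}

\begin{proof}
We may assume that $\phi\ne0$ and, by Lemma \ref{derivative}, that $q=1$. For
$j\ge0$ put
\[
a_j(Y)=\sum_{Z_h\subseteq Y,\ c_h\le j}
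r_h\big(e_h+\min(j,\ell_h)-c_h\big)\le a(Y).
\]
We prove the following statement by induction on $j$, for all $i$ at once. The
Proposition is its case $j=\ell_i$.
\begin{quote}
$(*_j)$ If $c_i\le j\le\ell_i$, and if $\phi\in\OO_{X,Z_i}$ vanishes to order
$\ge a_j(Y)$ along each $Y\supseteq Z_i$, then $v_i(\phi)+k_i\ge jr_i$.
\end{quote}
The statement $(*_0)$ is empty. Assume $(*_{j-1})$.

Suppose first that $c_i<j$. Then $a_j(Y)\ge a_{j-1}(Y)+r_i$ for each
$Y\supseteq Z_i$. Lemma \ref{derivative} gives a function $g$ vanishing to
order $\ge a_{j-1}(Y)$ along each such $Y$, with $v_i(\phi)\ge v_i(g)+r_i$.
Applying $(*_{j-1})$ to $g$ gives the assertion.

Suppose next that $c_i=j$, and put $W=Z_i$. Then
$a_j(Y)\ge a_{j-1}(Y)+\mu(W)$ for each $Y\supseteq W$. Lemma \ref{derivative}
gives a function $g$ vanishing to order $\ge a_{j-1}(Y)$ along each such $Y$,
with
\[
v_i(\phi)\ge v_i(g)+\mu(W)\,v_i(\mm_W).
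\]
If $Z_h\supsetneq W$ and $\ell_h\ge j-1$, then $c_h\le j-1$, and every
component containing $Z_h$ contains $W$. So $(*_{j-1})$ yields
$v_h(g)+k_h\ge(j-1)r_h$. Thus Lemma \ref{first} applies to $g$, and
$v_i(\phi)+k_i\ge jr_i$.
\end{proof}

\section{Degree Bounds}

We continue with the notation of \S1, and we now assume that $L_m$ is ample.
Then all the $L_j$ are ample. Put $\ell=\min(m,n)$, fix an ample line bundle
$H$, and set
\[
H_j=L_j\ \ (j<\ell),\qquad H_\ell=L_m,\qquad H_j=H\ \ (\ell<j\le n).
\]
Let $\kappa=(H_1\cdots H_n)$. When $H$ and all the $L_j$ equal $L$, this is
$\deg_L(X)$.

\begin{proposition}\label{degree}
One has
\[
\sum_ir_i\big(e_i\,(H_{c_i+1}\cdots H_n\cdot Z_i)+\ell_i-c_i\big)\le\kappa .
\]
\end{proposition}

\begin{proof}
We omit pull-backs to $V$ from the notation. For $j<\ell$, the section $f_j$ of
$H_j$ cuts out on $\Gamma_{j-1}$ the cycle
\[
[\Gamma_j]+\sum_ir_i\,[\Gamma_{j-1}\cap E_i].
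\]
By (G1) we may assume that the section $s_m$ of $H_\ell$ vanishes identically
on no component of $\Gamma_{\ell-1}$. It then cuts out
$\sum r_i[\Gamma_{\ell-1}\cap E_i]$ plus an effective cycle. Intersecting the
$j^{\rm th}$ of these relations with $H_{j+1}\cdots H_n$ and adding, we find
\[
\kappa\ge\sum_ir_i\sum_{j=1}^{\ell}b_{ij},\qquad
b_{ij}=\big(H_{j+1}\cdots H_n\cdot[\Gamma_{j-1}\cap E_i]\big)\ge0 .
\]
For $j=c_i$ the projection formula gives
$b_{ij}=e_i\,(H_{c_i+1}\cdots H_n\cdot Z_i)$. It remains to show that
$b_{ij}\ge1$ when $c_i<j\le\ell_i$. In this range $\Gamma_{j-1}\cap E_i$ is
non-empty, so it suffices to check that its components are not contracted by
$\nu$.

For a subvariety $T\subseteq V$ put $\epsilon(T)=\dim T-\dim\nu(T)$. Let $T'$
be a component of a general member $\Delta$ of a base-point free linear system
on $T$, whose line bundle is ample on the fibres of $\nu$. We claim that
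\[
\epsilon(T')\le\max(\epsilon(T)-1,0).
\]
Since $\epsilon(E_i)=c_i-1$, this will finish the proof.

The component $T'$ meets the open set $T^\circ$ on which the fibres of $T\to X$
have local dimension $\epsilon(T)$. This settles the case $\epsilon(T)=0$. If
$\epsilon(T)>0$, consider the irreducible variety of pairs $(y,\Delta)$ with
$y\in T^\circ\cap\Delta$. The pairs for which the fibre of $\Delta\to X$ has
dimension $\ge\epsilon(T)$ at $y$ form a closed subset. This subset is proper,
because the linear system defines a finite map on each fibre. So it meets a
general $\Delta$ in dimension $<\dim T-1$, and the claim follows.
\end{proof}

\begin{theorem}\label{mixed}
Assume the vanishing \eqref{van}, which is automatic when $U$ is affine. If
$\phi\in H^0(U,N)$ has multiplicity $\ge q\kappa$ at every point of $Z\cap U$,
then
\[
\phi=\sum_{|b|=q}h_bs^b\quad\text{with}\quad h_b\in H^0(U,N\otimes L^{-b}).
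\]
\end{theorem}

\begin{proof}
If $Z_i\subseteq Y$, then $r_i\le a(Y)\le\kappa$ by Proposition \ref{degree}.
So $a(Y)+(q-1)r_i\le q\kappa$, and Propositions \ref{orders} and
\ref{division} apply.
\end{proof}

\begin{proof}[Proof of the Theorem and the Corollary]
Take $H$ and all the $L_j$ equal to $L$. Statement (i) is Proposition
\ref{degree}. Statement (ii) follows from Propositions \ref{orders} and
\ref{division}, with $q=1$ and $U$ a small affine open set. For (iii), take
$U=X$ and $N=\OO_X(K_X+A)$. Then \eqref{van} holds by (0.2), since $A-jD$ is
big and nef for all $j\le p$. Under the hypothesis of (iv), condition
\eqref{val} holds directly, because $k_i\ge c_i-1$ and $v_i(\phi)$ is at least
the order of $\phi$ along $Z_i$. Finally, part (a) of the Corollary is the
affine case of Theorem \ref{mixed}, and part (b) follows from (i) and (iii).
\end{proof}

\begin{example}\label{weighted}
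We construct an ideal $\JJ$, generated by three cubics on $\PP^4$, for which no
exponents $a_i\ge0$ satisfy both
\[
\sum a_i\deg_L(Z_i)\le\deg_L(X)\qquad\text{and}\qquad
\bigcap\II_{Z_i}^{<a_i>}\subseteq\JJ .
\]
Use coordinates $t$, $x=(x_1,x_2)$, $y=(y_1,y_2)$, and let $o=(1:0:0:0:0)$. Let
$P$ be a general $2\times2$ matrix of linear forms in $x$ and $y$, with
adjugate $P^*$. The matrix
\[
B=\begin{pmatrix}tI&P\\P^*&0\end{pmatrix}\quad\text{satisfies}\quad
B^2=tB+(\det P)I .
\]
Let $\II$ be generated by the $2\times2$ minors of the two vectors $(x,y)$ and
$B(x,y)=(tx+Py,\,P^*x)$. Up to sign these minors are $x\wedge Py$ and the four
cubics
\[
G_{ab}=y_b\,(tx+Py)_a-x_a\,(P^*x)_b .
\]
Let $S$ be the zero set of $\II$.

Near $o$ the matrix $B$ has two distinct eigenvalues, each with a
two-dimensional eigenspace. Decomposing $(x,y)$ accordingly gives analytic
coordinates $(x',y')$, with linear parts $(x,y)$, in which
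\[
\II=(x_1',x_2')\cdot(y_1',y_2').
\]
Thus $\II=\II_S$ near $o$, and $S$ has two smooth branches there. By the
generality of $P$, the only point of $S$ with $x=0$ or $y=0$ is $o$. Where
$x\ne0$ and $y\ne0$, the equation $x\wedge Py=0$ implies $Py=\alpha x$ and
$P^*x=\beta y$ for some scalars, and the remaining equations say that
$t=\beta-\alpha$. So projection from $o$ identifies $S-\{o\}$ with an open
subset of the surface $x\wedge Py=0$, which is a general cubic through two skew
lines in $\PP^3$. Hence $S$ is irreducible of degree $3+2=5$. (It is a
projected quintic del Pezzo surface.)

Now take $\JJ=(G_{12},\,G_{21},\,G_{11}+G_{22})$ and $L=\OO_{\PP^4}(3)$. The
initial forms $x_1y_2$, $x_2y_1$, $x_1y_1+x_2y_2$ have no common zero on
$\PP^1\times\PP^1$, so $\JJ$ is a reduction of $\II$ at $o$. Near $o$ the
normalized blow-up of $\JJ$ is therefore a product of two blow-ups of $\CC^2$
at the origin, and $S$ is the only distinguished subvariety through $o$. Since
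$\deg_L(S)=45$ and $\deg_L(X)=81$, the inequality allows $S$ an exponent of at
most one. But $\II_S\not\subseteq\JJ$, because $\II_S$ needs four generators at
$o$.
\end{example}

\begin{remark}
The example leaves open whether a weighted inequality of this kind can always
be achieved by imposing conditions along further subvarieties of $Z$, and we
have not decided this. Our proofs also use the smoothness of $X$ and
characteristic zero, so that unlike \cite{LMSZ} we make no assertion about
singular varieties or other characteristics.
\end{remark}

\end{document}
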